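\documentclass{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill\rule{2mm}{2mm}\medskip}
\newenvironment{proof}{\noindent{\bf Proof:}}{\qed}
\newcommand{\re}{\mathbb R}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sn}[1]{[\![#1]\!]}

\title{Uniqueness in Law for the Non-Degenerate Stochastic Heat Equation:\\ the Critical H\"older Index for Nonlocal Noise Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
We consider the stochastic heat equation on the circle driven by space-time white noise. The noise coefficient is bounded away from zero and infinity, and is a H\"older continuous function, of index $\beta$, of the current state in $L^2$. We prove that uniqueness in law holds for all such coefficients if and only if $\beta>1/2$. In particular, the Stroock--Varadhan theorem fails for this equation. If the Laplacian is replaced by an operator with eigenvalues of order $k^{1/\delta}$, the critical index is $\delta$. We also show that, in every dimension, the martingale problem for super-Brownian motion with a uniformly positive, H\"older continuous, state-dependent branching rate can have more than one solution.

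\section{Introduction and main results}

This paper is about uniqueness in law for the equation
\begin{equation}\label{SHE}
\frac{\partial}{\partial t}u(t,x)=\frac12\Delta u(t,x)+\sigma(t,x,u_t)\dot W+b(t,x,u_t),\qquad t\ge0,\ x\in\mathbb T .
\end{equation}
The circle $\mathbb T=\re/2\pi\mathbb Z$ carries normalized Lebesgue measure, $\dot W$ is white in space and time, and the coefficients may depend on the whole profile $u_t=u(t,\cdot)$. Such dependence appears when the particles of an underlying system interact at a distance. We assume that $\sigma$ is bounded away from zero. In finite dimensions, non-degeneracy and continuity imply uniqueness in law by the theorem of Stroock and Varadhan \cite{SV}; Nadirashvili's counterexample \cite{Nad} has discontinuous coefficients. We determine how much regularity is needed for \eqref{SHE}.

Most earlier work concerns pointwise coefficients $\sigma=g(u(t,x))$. Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $g$ is H\"older continuous of index greater than $3/4$. Mytnik and Neuman \cite{MN} extended this to non-Lipschitz drifts that can be removed by Girsanov's theorem, and the index $3/4$ was reached in \cite{LXY1}. Below $3/4$ there are counterexamples in which $g$ vanishes \cite{MMP,LS}. For non-degenerate $g$, Han proved uniqueness in law for indices above $2/3$ in \cite{Han2}, and then for every positive index in \cite{Han3}.

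Less is known when $\sigma$ depends on the whole profile. The results of Zambotti \cite{Zam} and of Athreya, Bass, Gordina and Perkins \cite{ABGP} impose additional structure on the covariance. Bass and Perkins \cite{BP12} proved uniqueness in law on an interval when $\sigma$ is regular in $x$ and is H\"older continuous of index greater than $1/2$ in a weak norm of $u$. For H\"older continuity in $L^2$, the best result we know is Han's \cite{Han1}, which needs index greater than $3/4$ and allows operator-valued coefficients. We know of no earlier example of non-uniqueness in law for \eqref{SHE} with $b=0$ and a continuous, non-degenerate $\sigma$.

We state our results in a slightly more general setting.

\paragraph{Notation.}
Let $(\mathcal O,dx)$ be a $\sigma$-finite measure space such that $H=L^2(\mathcal O)$ is separable. The norm of $H$ is $\|\cdot\|$, and $\|Y\|_p=(E\|Y\|^p)^{1/p}$ for a random variable $Y$. Let $A$ be a self-adjoint operator on $H$ with an orthonormal eigenbasis $(e_k)_{k\ge1}$ and eigenvalues $0\le\lambda_1\le\lambda_2\le\dots$, and put $S_t=e^{-tA}$. Bounded functions on $\mathcal O$ act on $H$ by multiplication. The white noise is viewed as a cylindrical Wiener process $W$ on $H$.

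\paragraph{Assumption A.}
There are $\delta\in(0,1)$ and $C>1$ such that $C^{-1}k^{1/\delta}\le\lambda_k\le Ck^{1/\delta}$ for all large $k$.
\medskip

For $A=-\frac12\Delta$ on $\mathbb T$, or on an interval with Dirichlet or Neumann conditions, $\delta=1/2$. For $(-\Delta)^m$ on $\mathbb T^d$ with $m>d/2$, $\delta=d/(2m)$.

\begin{definition}
A solution with initial condition $u_0\in H$ is a continuous adapted $H$-valued process, defined on some filtered probability space with a cylindrical Wiener process $W$, such that
\begin{equation}\label{mild}
u_t=S_tu_0+\int_0^tS_{t-s}\sigma(s,\cdot,u_s)\,dW_s+\int_0^tS_{t-s}b(s,\cdot,u_s)\,ds,\qquad t\ge0 .
\end{equation}
Uniqueness in law means that all solutions with this initial condition have the same law on $C(\re_+,H)$.
\end{definition}

The coefficients $\sigma,b:\re_+\times\mathcal O\times H\to\re$ are measurable. We consider the following conditions, for all $t,x$ and $v,v'\in H$, with $\beta\in(0,1]$:
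\begin{gather}
0<c_0\le\sigma(t,x,v)\le C_0,\label{ell}\\
|\sigma(t,x,v)-\sigma(t,x,v')|\le L\|v-v'\|^\beta,\label{hol}\\
\|b(t,\cdot,v)\|\le C_0(1+\|v\|).\label{grow}
\end{gather}
No regularity in $t$ or $x$ is assumed.

\paragraph{Convention.}
The letter $C$ denotes finite constants that can differ between occurrences. They never depend on an approximation index or on a frequency level.

\begin{theorem}\label{T-uniq}
Suppose that Assumption A and \eqref{ell}--\eqref{grow} hold with $\beta>\delta$. Then for every $u_0\in H$ equation \eqref{mild} has a solution, and uniqueness in law holds.
\end{theorem}

For the heat equation, uniqueness already fails at the critical index.

\begin{theorem}\label{T-crit}
There is a continuous function $\sigma:\mathbb T\times L^2(\mathbb T)\to\re$ satisfying \eqref{ell} and \eqref{hol} with $\beta=1/2$, such that \eqref{SHE} with $b=0$ and $u_0=0$ has two solutions $u^+,u^-$ for which the laws of $u^+_t$ and $u^-_t$ differ for every $t\in(0,1]$.
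\end{theorem}

A bounded function of H\"older index $1/2$ has every smaller index. The two theorems therefore give our main result.

\begin{corollary}
Let $\beta\in(0,1]$. Uniqueness in law holds for \eqref{SHE}, for all initial conditions and all coefficients satisfying \eqref{ell}--\eqref{grow}, if and only if $\beta>1/2$.
\end{corollary}

Below the critical index a scalar coefficient close to a constant is enough, and this holds for every $\delta$.

\begin{theorem}\label{T-scalar}
Suppose that Assumption A holds. Let $0<\beta<\delta$, $\varepsilon>0$ and $u_0\in D(A^{1/2})$. There is a function $\sigma:H\to[1,1+\varepsilon]$, independent of $t$ and $x$, which satisfies \eqref{hol} with $L\le\varepsilon$ and for which uniqueness in law fails for \eqref{mild} with $b=0$.
\end{theorem}

Our last result concerns super-Brownian motion with a state-dependent branching rate $\gamma$. This is a continuous process $X$ with values in the space $M_F$ of finite measures on $\re^d$ such that, for $\phi\in C_b^2(\re^d)$,
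\begin{equation}\label{MP}
M_t(\phi)=X_t(\phi)-X_0(\phi)-\int_0^tX_s(\tfrac12\Delta\phi)\,ds,\qquad
\langle M(\phi)\rangle_t=\int_0^tX_s\big(\gamma(X_s,\cdot)\phi^2\big)\,ds,
\end{equation}
where $M(\phi)$ is a continuous martingale. The uniqueness question for \eqref{MP} is raised by Perkins in Section V.5 of \cite{Per}. Positive answers are known for classes of continuous rates on finite sets \cite{ABBP}, for classes of H\"older continuous rates on countable sets \cite{BP04}, and for rates depending on the local density when $d=1$ \cite{LXY2}. Let
\[
d_V(\mu,\nu)=\sup\{\mu(\phi)-\nu(\phi):\ |\phi|\le1,\ \operatorname{Lip}(\phi)\le1\}
\]
be the Vasershtein metric on $M_F$.

\begin{theorem}\label{T-sbm}
Let $d\ge1$, $0<\beta<1/5$ and $\varepsilon>0$, and let $X_0$ be a probability measure with a density in $C_c^2(\re^d)$. There is a function $\gamma:M_F\to[1,1+\varepsilon]$, independent of $x$, with
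$|\gamma(\mu)-\gamma(\nu)|\le\varepsilon\,d_V(\mu,\nu)^\beta$, for which \eqref{MP} has two solutions with different laws.
\end{theorem}

\begin{remark}\rm
The critical index comes from a comparison of two scales. In time $\tau$ the noise moves any one direction of $H$ by at most about $\tau^{1/2}$. A displacement of this size can change $\sigma$ by $\tau^{\beta/2}$. This change acts on about $\tau^{-\delta}$ modes, so it moves the solution by $\tau^{(1+\beta-\delta)/2}$. If $\beta>\delta$, the noise hides this feedback. Otherwise the coefficient can estimate its own recent value from high frequencies, and information can pass from infinite frequency to finite frequencies.
\end{remark}

\begin{remark}\rm
Several ingredients have precedents. A Gaussian reference field with a self-consistent variance is used in \cite{Han3}. Our seminorm \eqref{semi} is a Gaussian version of Campanato's \cite{Cam}, and Lemma \ref{L-cor} is the maximal correlation bound for sums of independent variables \cite{DKS}. Estimating a coefficient from high modes is standard in statistics for SPDEs \cite{HR}. The tree bound in Section \ref{S-crit} follows the majority argument for unreliable components \cite{vN}.
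\end{remark}

\begin{remark}\rm
Pointwise coefficients do not in general satisfy \eqref{hol}, so Theorem \ref{T-uniq} and the theorem of \cite{Han3} cover different equations. We do not settle the case of general operator-valued coefficients with $1/2<\beta\le3/4$, and we do not claim that $1/5$ is optimal in Theorem \ref{T-sbm}.
\end{remark}

Section \ref{S-uniq} contains the proof of Theorem \ref{T-uniq}, and Section \ref{S-crit} that of Theorem \ref{T-crit}. Theorems \ref{T-scalar} and \ref{T-sbm} are proved together in Section \ref{S-scalar}.

\section{Proof of Theorem \ref{T-uniq}}\label{S-uniq}

Put $\kappa=(\beta-\delta)/2>0$ and fix $\alpha\in(1-2\kappa,1)$. Let $p_r(x)=\sum_ke^{-2\lambda_kr}e_k(x)^2$. For a bounded function $h$,
\begin{equation}\label{HS}
\|S_rh\|_{HS}^2=\int p_r(x)h(x)^2dx,\qquad \int p_r(x)\,dx\le Cr^{-\delta}\quad(0<r\le1),
\end{equation}
where $S_rh$ denotes the composition of $S_r$ with multiplication by $h$.

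\subsection{Auxiliary Lemmas}

The first lemma is the standard compactness method; see \cite{GG} and Chapter 8 of \cite{DZ}. It uses only Assumption A.

\begin{lemma}\label{L-tight}
If $\eta$ is predictable and $|\eta|\le C_0$, then $E\sup_{t\le T}\|\int_0^tS_{t-s}\eta_s\,dW_s\|^2\le C(T)$. Suppose that $\sigma_n$ and $\sigma$ satisfy \eqref{ell}, and that $\sigma_n(t,x,v_n)\to\sigma(t,x,v)$ for all $t,x$ whenever $v_n\to v$ in $H$. Then solutions with coefficients $\sigma_n$, zero drift and a fixed initial condition are tight in $C(\re_+,H)$, and every limit point is the law of a solution with coefficient $\sigma$.
\end{lemma}

Indeed, the moment bound and tightness follow from \eqref{HS} by factorization. The brackets $\int_0^t\int\sigma_n^2e_ke_l\,dx\,ds$ of the coordinate martingales converge by dominated convergence, which identifies the limit.

\paragraph{Notation.}
Let $\mathcal G(s)$ be the class of Gaussian vectors $G$ in $H$, with arbitrary mean, whose covariance operator satisfies $\Cov G\le sI$. Write $\sd(Y)=\|Y-EY\|_2$. For bounded continuous $g:H\to H$ define
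\begin{equation}\label{semi}
\sn g=\sup_{s>0}\ \sup_{G\in\mathcal G(s)}s^{-\alpha/2}\sd(g(G)).
\end{equation}
Note that $s$ bounds the operator norm of $\Cov G$ and not its trace. We write $[g]_\alpha$ for the usual H\"older seminorm.

\begin{lemma}\label{L-semi}
\begin{itemize}
\item[(a)] $[g]_\alpha\le C\sn g$.
\item[(b)] Let $\phi\in C_b^1(H)$ and $G\in\mathcal G(s)$. Let $Z$ be centered, and not necessarily independent of $G$. Then
\[
|E\phi(G+Z)-E\phi(G)|\le C\sn{\nabla\phi}\big(s^{\alpha/2}\|Z\|_2+\|Z\|_2^{1+\alpha}\big).
\]
\item[(c)] For $\phi\in C_b^1(H)$, $y\in H$ and $\varepsilon>0$,
\[
\|\nabla\phi(y)\|\le2\varepsilon^{-1}\sup_{\|y'-y\|\le\varepsilon}|\phi(y')|+\varepsilon^\alpha[\nabla\phi]_\alpha .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix a unit vector $e$ and a standard normal variable $\zeta$, and put $m_r(y)=Eg(y+r\zeta e)$. The densities of $N(0,r^2/4)$ and $N(r,r^2)$ with respect to $N(0,r^2)$ have $L^2$ norm at most $2$. By the Cauchy--Schwarz inequality,
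\[
\|m_{r/2}(y)-m_r(y)\|\le2\sn gr^\alpha,\qquad\|m_r(y+re)-m_r(y)\|\le2\sn gr^\alpha .
\]
Summing the first bound over dyadic scales gives $\|g(y)-m_r(y)\|\le C\sn gr^\alpha$, and (a) follows. Next,
\begin{equation}\label{taylor}
|\phi(y+z)-\phi(y)-\langle\nabla\phi(y),z\rangle|\le[\nabla\phi]_\alpha\|z\|^{1+\alpha}.
\end{equation}
This gives (c). It also gives (b), because $E\langle\nabla\phi(G),Z\rangle=E\langle\nabla\phi(G)-E\nabla\phi(G),Z\rangle$.
\end{proof}

\begin{lemma}\label{L-cor}
Let $\xi$ and $\Gamma$ be independent Gaussian vectors in $H$ with $m\Cov\xi\le\Cov\Gamma$ for an integer $m\ge0$. For bounded measurable $g:H\to H$,
\[
\sd\big(E[g(\xi+\Gamma)\mid\xi]\big)\le(m+1)^{-1/2}\sd(g(\xi+\Gamma)).
\]
\end{lemma}

\begin{proof}
We may assume that both vectors are centered and that $\Gamma=\xi_1+\dots+\xi_m+\Gamma'$, where $\xi_0=\xi,\xi_1,\dots,\xi_m$ are i.i.d.\ and $\Gamma'$ is an independent Gaussian vector. Put $Y=g(\xi+\Gamma)$. The variables $E[Y|\xi_i]-EY$, $0\le i\le m$, are projections of $Y-EY$ on mutually orthogonal subspaces of $L^2(\Omega;H)$. By symmetry they have equal norms. Apply Bessel's inequality.
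\end{proof}

The next lemma shows that over time $\tau$ the solution is Gaussian, up to an error that is much smaller than $\sqrt\tau$ in the norm of $H$. We assume here that $\sigma$ satisfies \eqref{ell} and \eqref{hol}, and is also Lipschitz in $v$, uniformly in $(t,x)$. No constant will depend on the Lipschitz constant. Let $Y^{t,y}$ be the strong solution with zero drift that starts from $y$ at time $t$.

\begin{lemma}\label{L-gauss}
There is $\tau_0\in(0,1]$ with the following property. Given $t\ge0$, $\tau\in(0,\tau_0]$ and $\xi\in\mathcal G(\tau)$, there are centered Gaussian vectors $\Gamma_r$, built from the noise that drives $Y$, and Borel functions $\Theta_r:H\to\re_+$, such that for $0\le r\le\tau$:
\begin{itemize}
\item[(i)] $c_0^2rS_{2r}\le\Cov\Gamma_r\le C_0^2rI$;
\item[(ii)] if $\|y'-y\|\le\sqrt\tau$, then $Z_r=Y^{t,y'}_{t+r}-S_ry'-\Gamma_r$ is centered and $\|Z_r\|_2\le\Theta_r(y)$;
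\item[(iii)] $\|\Theta_r(\xi)\|_4\le C\tau^{1/2+\kappa}$.
\end{itemize}
\end{lemma}

\begin{proof}
Shift time so that $t=0$, and take $\xi$ independent of $W$. Gaussian concentration \cite{Led} states that $\|F(G)-EF(G)\|_4\le C\sqrt s\operatorname{Lip}(F)$ for $G\in\mathcal G(s)$ and $F:H\to\re$. If $F$ is $\beta$-H\"older with constant $L$, then $y\mapsto\inf_v\{F(v)+Ls^{(\beta-1)/2}\|y-v\|\}$ is within $Ls^{\beta/2}$ of $F$. Hence in that case
\begin{equation}\label{conc}
\|F(G)-EF(G)\|_4\le CLs^{\beta/2}.
\end{equation}

Let $h=\tau^{1/(1-\delta)}$. Define a deterministic function $\bar\sigma$, successively for $r\in[0,h],(h,2h],\dots$, by
\[
\bar\sigma(r,x)=E\,\sigma(r,x,S_r\xi+\Gamma_r^h),\qquad\Gamma_r^h=\int_0^{(r-h)_+}S_{r-q}\bar\sigma(q,\cdot)\,dW_q .
\]
It takes values in $[c_0,C_0]$. Put $\Gamma_r=\int_0^rS_{r-q}\bar\sigma(q,\cdot)\,dW_q$. Then (i) holds, since $S_{2r}\le S_{2q}\le I$ for $q\le r$. We have $S_r\xi+\Gamma^h_r\in\mathcal G((1+C_0^2)\tau)$, and $\|\Gamma_r-\Gamma_r^h\|_4\le C\sqrt\tau$ by \eqref{HS}. So \eqref{conc} and \eqref{hol} give, for all $r\le\tau$ and all $x$,
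\begin{equation}\label{profile}
\|\sigma(r,x,S_r\xi+\Gamma_r)-\bar\sigma(r,x)\|_4\le C\tau^{\beta/2}.
\end{equation}
Define
\[
\psi_y(r)=\tau^{1+2\kappa}+\int_0^r\!\!\int p_{r-q}(x)\,E|\sigma(q,x,S_qy+\Gamma_q)-\bar\sigma(q,x)|^2\,dx\,dq .
\]
By \eqref{HS}, \eqref{profile} and the inequalities of Minkowski and Jensen, $\|\psi_\xi(r)\|_2\le C\tau^{1+2\kappa}$.

The variable $Z_r$ is a stochastic integral, so it is centered. Put $z(r)=E\|Z_r\|^2$. Use the It\^o isometry, \eqref{HS}, \eqref{hol} and the inequality $\|Z_q\|^{2\beta}\le\tau^{\beta-1}\|Z_q\|^2+\tau^\beta$ to get
\begin{equation}\label{volt}
z\le\mathcal Kz+C\psi_y,\qquad\text{where}\quad\mathcal Kz(r)=C\tau^{\beta-1}\int_0^r(r-q)^{-\delta}z(q)\,dq .
\end{equation}
The positive operator $\mathcal K$ has norm at most $C\tau^{2\kappa}$ on bounded functions on $[0,\tau]$. Choose $\tau_0$ so that this is at most $1/2$. Since $z$ is bounded, (ii) holds with $\Theta_r(y)^2=C\sum_{i\ge0}\mathcal K^i\psi_y(r)$. Minkowski's inequality then gives (iii).
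\end{proof}

\subsection{Proof of Theorem \ref{T-uniq}}

We take $b=0$ until Step 4.

\paragraph{Step 1. Smooth Approximations}
Let $\Pi_n$ be the projection on the span of $e_1,\dots,e_n$. Let $\rho_n$ be a smooth probability density on $\Pi_nH$ supported in the ball of radius $1/n$, and put
\[
\sigma_n(t,x,v)=\int\sigma(t,x,\Pi_nv+w)\rho_n(w)\,dw .
\]
These functions satisfy \eqref{ell} and \eqref{hol} with the same constants, and
\begin{equation}\label{approx}
|\sigma_n(t,x,v)-\sigma(t,x,v)|\le L(\|v-\Pi_nv\|+1/n)^\beta .
\end{equation}
Lemma \ref{L-tight} now gives a solution for $\sigma$ from every initial time and state.

Fix $T>0$ and a function $f$ of finitely many coordinates that is bounded and smooth, with bounded derivatives. Let $Y^{t,y}$ be the solution with coefficient $\sigma_n$, and for large $n$ set
\[
U_n(t,y)=Ef(Y_T^{t,y}),\qquad g_t=\nabla U_n(t,\cdot),\qquad N=\sup_{t\le T}\sn{g_t}.
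\]
The process $\Pi_nY$ solves an SDE in $\re^n$ whose coefficients have bounded spatial derivatives of all positive orders. Hence $g_t$ depends on $n$ coordinates and is bounded and Lipschitz, uniformly in $t\le T$. For $G\in\mathcal G(s)$ we get $\sd(g_t(G))\le\|g_t\|_\infty\wedge\sqrt{ns}\operatorname{Lip}(g_t)$. Thus $N<\infty$.

\paragraph{Step 2. A Bound on $N$ Independent of $n$}
Let $K\ge1$, $t\le T$ and $\xi\in\mathcal G(s)$, and suppose that $\tau:=Ks\le\tau_0$. Apply Lemma \ref{L-gauss} to $\sigma_n$. Put $r=\tau\wedge(T-t)$ and
\[
F(y)=EU_n(t+r,S_ry+\Gamma_r),\qquad\text{so that}\qquad\nabla F(y)=S_rEg_{t+r}(S_ry+\Gamma_r).
\]
The Markov property gives $U_n(t,y')=EU_n(t+r,Y^{t,y'}_{t+r})$. By Lemmas \ref{L-gauss}(ii) and \ref{L-semi}(b),
\[
\sup_{\|y'-y\|\le\sqrt\tau}|U_n(t,y')-F(y')|\le CN\big(\tau^{\alpha/2}\Theta_r(y)+\Theta_r(y)^{1+\alpha}\big).
\]
By Lemma \ref{L-semi}(a), both $[g_t]_\alpha$ and $[\nabla F]_\alpha$ are at most $CN$. Apply Lemma \ref{L-semi}(c) to $U_n(t,\cdot)-F$ at $y=\xi$, with $\varepsilon=\tau^{(1+\kappa)/2}$. Together with Lemma \ref{L-gauss}(iii) this gives
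\begin{equation}\label{graderr}
\|g_t(\xi)-\nabla F(\xi)\|_2\le CN\big(\varepsilon^{-1}\tau^{(1+\alpha)/2+\kappa}+\varepsilon^\alpha\big)\le CN\tau^{\alpha(1+\kappa)/2}.
\end{equation}

Next we bound $\sd(\nabla F(\xi))$. Note that $S_r\xi+\Gamma_r\in\mathcal G((1+C_0^2)\tau)$. If $r=\tau$, then
\[
c_0^2K\Cov(S_\tau\xi)\le c_0^2\tau S_{2\tau}\le\Cov\Gamma_\tau,
\]
and Lemma \ref{L-cor} with $m=\lfloor c_0^2K\rfloor$ gives $\sd(\nabla F(\xi))\le CK^{-1/2}N\tau^{\alpha/2}$. If $r<\tau$, then $g_{t+r}=\nabla f$, and Jensen's inequality gives $\sd(\nabla F(\xi))\le C\sn{\nabla f}\tau^{\alpha/2}$. In both cases, by \eqref{graderr},
\[
s^{-\alpha/2}\sd(g_t(\xi))\le CN\big(K^{(\alpha-1)/2}+K^{\alpha/2}(Ks)^{\alpha\kappa/2}\big)+CK^{\alpha/2}\sn{\nabla f},
\]
with $C$ independent of $K$. Since $\alpha<1$, we can choose first $K$ and then $s_0\le\tau_0/K$ so that the first term is at most $N/2$ for all $s\le s_0$.

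For $s>s_0$, parts (a) and (c) of Lemma \ref{L-semi} give, for any $\varepsilon>0$,
\[
s^{-\alpha/2}\sd(g_t(\xi))\le s_0^{-\alpha/2}\big(2\varepsilon^{-1}\|f\|_\infty+CN\varepsilon^\alpha\big).
\]
Choose $\varepsilon$ so that the coefficient of $N$ is at most $1/2$. Taking suprema and using $N<\infty$, we obtain
\begin{equation}\label{Nbound}
N\le C(\|f\|_\infty+\sn{\nabla f}).
\end{equation}

\paragraph{Step 3. Comparison with an Arbitrary Solution}
From now on constants may depend on $f$ and $T$. Let $u$ be any solution with coefficient $\sigma$. Let $t+\tau\le T$ with $\tau$ small. Let $Y$ solve the equation with coefficient $\sigma_n$ on $[t,t+\tau]$, with $Y_t=u_t$ and with the same noise as $u$. Put $D=u_{t+\tau}-Y_{t+\tau}$. Then $E[D|\mathcal F_t]=0$. The argument used for \eqref{volt}, together with \eqref{approx}, gives
\begin{equation}\label{Dbound}
\|D\|_2^2\le C(\tau^{1+2\kappa}+\omega_n),\qquad\omega_n:=E\sup_{q\le T}(\|u_q-\Pi_nu_q\|+1/n)^{2\beta}.
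\end{equation}
The path of $u$ on $[0,T]$ has compact range, so $\omega_n\to0$ by dominated convergence.

Lemma \ref{L-gauss} with $\xi=y$, Lemma \ref{L-semi}(a) and \eqref{Nbound} show that
$\sd(g_{t+\tau}(Y^{t,y}_{t+\tau}))\le C\tau^{\alpha/2}$ for every $y$. Hence $\ell=E[g_{t+\tau}(Y_{t+\tau})|\mathcal F_t]$ satisfies $\|g_{t+\tau}(Y_{t+\tau})-\ell\|_2\le C\tau^{\alpha/2}$. For $B\in\mathcal F_t$ we have $E[1_B\langle\ell,D\rangle]=0$ and $E[1_BU_n(t,u_t)]=E[1_BU_n(t+\tau,Y_{t+\tau})]$. Therefore \eqref{taylor} gives
\[
\big|E\big[1_B\big(U_n(t+\tau,u_{t+\tau})-U_n(t,u_t)\big)\big]\big|\le C\big(\tau^{\alpha/2}\|D\|_2+\|D\|_2^{1+\alpha}\big).
\]
Fix $t_0<T$ and $B\in\mathcal F_{t_0}$, and sum over a partition of $[t_0,T]$ into intervals of length $\tau$. By \eqref{Dbound},
\[
\limsup_{n\to\infty}\big|E[1_Bf(u_T)]-E[1_BU_n(t_0,u_{t_0})]\big|\le C\tau^{\kappa-(1-\alpha)/2}.
\]
The exponent is positive and $\tau$ can be taken arbitrarily small, so the left side is zero.

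Applied to a solution that starts from $y$ at time $t_0$, this shows that $U(t_0,y)=\lim_nU_n(t_0,y)$ exists for every $y$. By bounded convergence, every solution satisfies
\[
E[f(u_T)\mid\mathcal F_{t_0}]=U(t_0,u_{t_0}).
\]
The function $U$ does not depend on the solution, and our functions $f$ determine probability measures on $H$. By induction on the number of times, all solutions from $u_0$ have the same finite-dimensional distributions.

\paragraph{Step 4. The Drift}
As in \cite{MN}, we remove the drift by Girsanov's theorem. Let $u$ solve \eqref{mild}. Put $h_t=(b/\sigma)(t,\cdot,u_t)$ and
\[
\mathcal L_t=\exp\Big(-\int_0^t\langle h_s,dW_s\rangle-\frac12\int_0^t\|h_s\|^2ds\Big).
\]
Let $\zeta_R$ be the first time that $\|u_t\|\ge R$. Under the probability measure $\mathcal L_{T\wedge\zeta_R}P$, the process $u$ solves the equation without drift up to $T\wedge\zeta_R$. By Lemma \ref{L-tight}, $E[\mathcal L_{T\wedge\zeta_R};\zeta_R\le T]\le CR^{-2}$. Hence $E\mathcal L_T=1$.

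Under $Q=\mathcal L_TP$, the process $u$ is a solution without drift, driven by $\widetilde W=W+\int_0^\cdot h_s\,ds$. By \eqref{ell}, $\widetilde W$ is recovered from the martingale parts of the coordinates of $u$. Step 3 therefore determines the joint law of $(u,\widetilde W)$ under $Q$. Since
\[
\frac{dP}{dQ}=\exp\Big(\int_0^T\langle h_s,d\widetilde W_s\rangle-\frac12\int_0^T\|h_s\|^2ds\Big),
\]
the law of $u$ under $P$ is determined as well. Existence follows from the reverse change of measure, where \eqref{grow} and Gronwall's lemma give the bound for $\zeta_R$. \qed

\section{Proof of Theorem \ref{T-crit}}\label{S-crit}

We build a sequence of signals $s_j(u)\in[-1,1]$. The signal $s_{j+1}$ is written into the $j$-th Fourier coefficient of $\sigma^2$. The signal $s_j$ reads that coefficient from the correlations of $u$ at frequencies of order $64^j$. A sign imposed at a very high level is then passed to all lower levels.

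\paragraph{Step 1. Construction of the Coefficient}
Write $\hat v(k)=\int v(x)e^{-ikx}dx$. Let $K\ge1$ and $j_0\ge1$ be constants, to be chosen in this order. For $j\ge j_0$ put
\[
n_j=64^j,\qquad c_j=Kn_j^{-1/2},\qquad\theta_j=4n_j^{-2}.
\]
For $n_j<k\le2n_j$ put $\mu_k=\frac12(k^2+(k+j)^2)$, so that $n_j^2\le\mu_k\le7n_j^2$. Define
\[
R_j(v)=\frac1{c_jn_j}\sum_{n_j<k\le2n_j}\mu_k\operatorname{Re}\big(\hat v(k+j)\overline{\hat v(k)}\big),\qquad
\varrho_j(r)=\frac1{n_j}\sum_{n_j<k\le2n_j}\mu_ke^{-\mu_kr}.
\]
The function $\varrho_j$ is a probability density on $\re_+$, and
\begin{equation}\label{rho}
\varrho_j\le7n_j^2,\qquad\int_{\theta_j}^\infty\varrho_j(r)\,dr\le e^{-4}<\frac1{32}.
\end{equation}

Let $\Lambda_j$ be the projection on the frequencies $n_j<|k|\le3n_j$. These projections are mutually orthogonal, and $R_j=R_j\circ\Lambda_j$. Let $\pi_j$ be $\Lambda_j$ followed by the nearest point projection on the ball of radius $(5/n_j)^{1/2}$ about the origin. With $\Phi(z)=(-1)\vee(4z\wedge1)$, set
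\begin{equation}\label{coef}
s_j(v)=\Phi(R_j(\pi_jv)),\qquad\sigma(x,v)^2=1+\sum_{j\ge j_0}2c_j\,s_{j+1}(v)\cos(jx).
\end{equation}
We take $j_0$ so large that $\sum_{j\ge j_0}2c_j\le1/2$. Then $1/2\le\sigma^2\le3/2$.

The gradient of $R_j$ at $v$ has norm at most $14n_jc_j^{-1}\|\Lambda_jv\|$. So $s_j$ is Lipschitz with constant $Cn_j$. Summing two geometric series, we get
\[
|\sigma(x,v)^2-\sigma(x,v')^2|\le CK\sum_jn_j^{-1/2}\big(1\wedge n_j\|v-v'\|\big)\le CK\|v-v'\|^{1/2}.
\]
Thus $\sigma$ is continuous and satisfies \eqref{ell} and \eqref{hol} with $\beta=1/2$.

For $m\ge j_0$, define $\sigma_m^\pm$ by \eqref{coef} with $s_{m+1}$ replaced by the constant $\pm1$ and the terms with $j>m$ omitted. These coefficients are Lipschitz in $v$, and both sequences converge uniformly to $\sigma$. In Steps 2 and 3, $u$ is the solution from $0$ with coefficient $\sigma_m^+$, the symbol $s_{m+1}$ means $1$, and $j_0\le j\le m$.

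\paragraph{Step 2. The Reading Errors}
First we show that the cutoff in $\pi_j$ is rarely active. Let $n=n_j$ and $\eta_j(t)=n\|\Lambda_ju_t\|^2$. The range of $\Lambda_j$ has dimension $4n$, and $\int(\sigma_m^+)^2dx=1$. By It\^o's formula, $\eta_j$ has drift at most $n^2(4-\eta_j)$ and quadratic variation rate at most $6n\eta_j$. With $z=(\eta_j-4)_+$, the drift of $z^6$ is therefore at most
\[
-6n^2z^6+90n(z+4)z^4\le C/n .
\]
Optional stopping gives $P(\sup_{t\le1}\eta_j(t)\ge5)\le C/n_j$. Let $\zeta$ be the first time that one of $\eta_{j_0},\dots,\eta_m$ reaches $5$. If $j_0$ is large, then
\begin{equation}\label{zeta}
P(\zeta\le1)\le1/8\qquad\text{for all }m .
\end{equation}

The covariation rate of $\hat u(k+j)$ and $\overline{\hat u(k)}$ is the $j$-th Fourier coefficient of $(\sigma_m^+)^2$, which is $c_js_{j+1}(u)$. It\^o's formula for $r\mapsto R_j(S_{t-r}u_r)$ gives, for $t\le\zeta$,
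\begin{equation}\label{read}
R_j(u_t)=\int_0^t\varrho_j(r)\,s_{j+1}(u_{t-r})\,dr+N_j(t),\qquad
N_j(t)=\int_0^t\langle\psi_{j,t}(r),\sigma_m^+(\cdot,u_r)\,dW_r\rangle .
\end{equation}
Here $\psi_{j,t}(r)$ is $1_{\{r\le t\wedge\zeta\}}$ times the gradient of $R_j\circ S_{t-r}$ at $u_r$, and the second formula defines $N_j(t)$ for all $t$. We have
\begin{equation}\label{psi}
\psi_{j,t}(r)\in\Lambda_jH,\qquad\|\psi_{j,t}(r)\|\le CK^{-1}n_je^{-n_j^2(t-r)}1_{\{r\le t\}} .
\end{equation}

Call a finite set $\mathcal C$ of pairs $(j,t)$ \emph{separated} if any two of its elements with the same level $j$ have times at least $\theta_j$ apart. For such a set, $\sum_{t\ge r:\,(j,t)\in\mathcal C}e^{-n_j^2(t-r)}\le2$ for all $j$ and $r$. By \eqref{psi} and the orthogonality of the spaces $\Lambda_jH$, the sum $\sum_{(j,t)\in\mathcal C}N_j(t)$ is the terminal value of a continuous martingale whose bracket is at most
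\[
CK^{-2}\sum_{(j,t)\in\mathcal C}\int_0^tn_j^2e^{-n_j^2(t-r)}dr\le CK^{-2}|\mathcal C| .
\]
The exponential martingale inequality gives
\begin{equation}\label{peierls}
P\big(N_j(t)<-\tfrac14\text{ for all }(j,t)\in\mathcal C\big)\le p^{|\mathcal C|},\qquad p=e^{-K^2/C}.
\end{equation}
The constant $C$ here is absolute. We fix $K$ so that $p\le1/200$.

\paragraph{Step 3. Transmission of the Sign}
Let $\chi_j(t)$ be the indicator of the event $\{s_j(u_t)<1,\ t\le\zeta\}$, and let $\chi_{m+1}=0$. Fix $t\ge2\theta_j$ and put
\[
w=\int_0^{\theta_j}\varrho_j(r)\chi_{j+1}(t-r)\,dr .
\]
Suppose that $\chi_j(t)=1$ and $N_j(t)\ge-1/4$. By \eqref{read} and \eqref{rho},
\[
\frac14>R_j(u_t)\ge1-\frac2{32}-2w-\frac14,
\]
so $w>1/5$. An interval of length $6\theta_{j+1}$ has $\varrho_j$-measure at most $168/64^2<1/10$, and $w(w-1/10)>1/50$. It follows that
\begin{equation}\label{rec}
\chi_j(t)\le1_{\{N_j(t)<-1/4\}}
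+50\int_0^{\theta_j}\!\!\int_0^{\theta_j}1_{\{|r-r'|\ge3\theta_{j+1}\}}\,\chi_{j+1}(t-r)\chi_{j+1}(t-r')\,\varrho_j(r)\varrho_j(r')\,dr\,dr' .
\end{equation}

The times $t-r$ and $t-r'$ are at least $2\theta_{j+1}$, so we can iterate \eqref{rec} until level $m$. This bounds $\chi_j(t)$ by a finite sum over ordered rooted trees in which each vertex has zero or two children. Each vertex carries a level and a time. A tree contributes a factor $50$ for every internal vertex, multiplied by an integral over the times against a deterministic sub-probability measure. The integrand is the indicator that $N_i(t')<-1/4$ at every leaf $(i,t')$.

The leaves form a separated set. Indeed, the descendants of a vertex $(l,t')$ have times in $[t'-2\theta_l,t']$. Two distinct leaves of level $i$ equal, or descend from, two siblings of some level $l\le i$. The times of these siblings differ by at least $3\theta_l$, so the times of the leaves differ by at least $\theta_l\ge\theta_i$.

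We may therefore apply \eqref{peierls} to each term. Summing over trees gives $E\chi_j(t)\le q_j$, where
\[
q_{m+1}=0,\qquad q_i=p+50q_{i+1}^2 .
\]
Since $p\le1/200$, induction gives $q_i\le2p$. Together with \eqref{zeta}, this shows that
\begin{equation}\label{plus}
P(s_j(u_t)=1)\ge3/4,\qquad j_0\le j\le m,\quad2\theta_j\le t\le1 .
\end{equation}
Reversing signs, the same proof gives $P(s_j(u_t)=-1)\ge3/4$ for the solution with coefficient $\sigma_m^-$.

\paragraph{Step 4. Passage to the Limit}
By Lemma \ref{L-tight}, along a subsequence the solutions with coefficients $\sigma_m^\pm$ converge in law to solutions $u^\pm$ with coefficient $\sigma$. Given $t\in(0,1]$, choose $j\ge j_0$ with $2\theta_j\le t$. The sets $\{s_j=1\}$ and $\{s_j=-1\}$ are closed and disjoint. By \eqref{plus} and the Portmanteau theorem, $P(s_j(u_t^\pm)=\pm1)\ge3/4$. Hence $u_t^+$ and $u_t^-$ have different laws. \qed

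\section{Proof of Theorems \ref{T-scalar} and \ref{T-sbm}}\label{S-scalar}

We treat the two theorems together and call the solution $X$ in both.

\paragraph{Notation.}
In Case H (Theorem \ref{T-scalar}) the state space is $H$, and we put $Y_k(v)=\langle v,e_k\rangle$ and $\mathfrak m(v)=1$. In Case B (Theorem \ref{T-sbm}) the state space is $(M_F,d_V)$, and we put $Y_k(\mu)=\mu(e^{ikx_1})$, $\lambda_k=k^2/2$ and $\mathfrak m(\mu)=\mu(1)$. A \emph{process with rate $a$} is a solution from the given initial state in which $\sigma^2$, respectively $\gamma$, is replaced by a predictable process $a_t\in[1,2]$ that does not depend on $x$.

In this section $n_j=2^j$, with $j$ large, and
\[
V_j=\frac1{n_j}\sum_{n_j<k\le2n_j}2\lambda_k|Y_k|^2,\qquad
\hat a_j=4\wedge\frac{V_j}{\mathfrak m\vee\frac12},\qquad
\varrho_j(r)=\frac1{n_j}\sum_{n_j<k\le2n_j}2\lambda_ke^{-2\lambda_kr}.
\]

\subsection{Auxiliary Lemmas}

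The statistic $\hat a_j$ estimates the recent value of the rate, whatever the rate is.

\begin{lemma}\label{L-read}
Let $\rho\in(0,1/2)$, $c_j=n_j^{-\rho}$ and $T=1/64$. If $j_0$ is large enough, then for every process with rate $a$, with probability at least $3/4$,
\begin{equation}\label{good}
\Big|\hat a_j(X_t)-\int_0^t\varrho_j(t-s)a_s\,ds\Big|\le\frac{c_j}{16}\qquad\text{for all }t\le T,\ j\ge j_0 .
\end{equation}
\end{lemma}

\begin{proof}
All bounds below are uniform in $a$ and in $t\le1$, and hold for every $p\ge2$. Write $n=n_j$, $Y_k(t)=Y_k(X_t)$ and $\mathfrak m_t=\mathfrak m(X_t)$. In both cases $dY_k=-\lambda_kY_k\,dt+dM_k$, where
\[
d\langle M_k,\overline{M_k}\rangle=a_t\mathfrak m_t\,dt,\qquad|d\langle M_k,\overline{M_l}\rangle|\le2\,\Xi_{k-l}(t)\,dt .
\]
Here $\Xi_k=1_{\{k=0\}}$ in Case H and $\Xi_k=|Y_k|$ in Case B. Burkholder's inequality, Gronwall's lemma and the assumptions on the initial state give
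\[
\|\mathfrak m_t\|_p\le C_p,\quad\|\mathfrak m_t-\mathfrak m_s\|_p\le C_p|t-s|^{1/2},\quad
\|Y_k(t)\|_p\le C_p\lambda_k^{-1/2},\quad\|\Xi_k(t)\|_p\le\frac{C_p}{1+|k|},
\]
the third bound being for $\lambda_k>0$. By It\^o's formula,
\[
V_j(X_t)=\frac1n\sum_k2\lambda_ke^{-2\lambda_kt}|Y_k(0)|^2+\int_0^t\varrho_j(t-s)a_s\mathfrak m_s\,ds+\mathcal N_j(t),
\]
where the sums run over $n<k\le2n$ and
\[
\mathcal N_j(t)=\frac4n\operatorname{Re}\sum_k\lambda_k\int_0^te^{-2\lambda_k(t-s)}\overline{Y_k(s)}\,dM_k(s).
\]
The first term in the formula for $V_j(X_t)$ is at most $C/n$. Replacing $\mathfrak m_s$ by $\mathfrak m_t$ in the second term changes it by at most $C_p/n$ in $L^p$. The inequalities of Burkholder, Minkowski and H\"older give
\[
\|\mathcal N_j(t)\|_p^2\le\frac{C_p}{n^2}\sum_{k,l}\frac{\sqrt{\lambda_k\lambda_l}}{\lambda_k+\lambda_l}\cdot\frac1{1+|k-l|}\le C_p\frac{\log n}n .
\]
So $\mathcal E_j(t)=V_j(X_t)-\mathfrak m_t\int_0^t\varrho_j(t-s)a_s\,ds$ satisfies $\|\mathcal E_j(t)\|_p\le C_p(\log n/n)^{1/2}$.

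The eigenvalues in the block grow polynomially in $n$. The equations for $Y_k$ therefore also give the crude bound $\|\mathcal E_j(t)-\mathcal E_j(s)\|_p\le C_pn^B|t-s|^{1/2}$, with $B$ independent of $p$. Fix $\rho'\in(\rho,1/2)$. A geometric mean of the two bounds gives, for some small $\vartheta>0$,
\[
\|\mathcal E_j(t)-\mathcal E_j(s)\|_p\le C_pn^{-\rho'}|t-s|^\vartheta .
\]
For $p>1/\vartheta$, Kolmogorov's continuity theorem yields $\|\sup_{t\le1}|\mathcal E_j(t)|\,\|_p\le C_pn_j^{-\rho'}$. By Markov's inequality, if $j_0$ is large then
\[
\sum_{j\ge j_0}P\Big(\sup_{t\le1}|\mathcal E_j(t)|>\frac{c_j}{32}\Big)\le\frac18 .
\]
Doob's inequality gives $P(\inf_{t\le T}\mathfrak m_t<1/2)\le8T=1/8$. Outside these events \eqref{good} holds.
\end{proof}

In Case B we use the following standard counterpart of Lemma \ref{L-tight}; see \cite{MR} and Sections II.4 and V.5 of \cite{Per}.

\begin{lemma}\label{L-tight2}
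For every continuous $\gamma:M_F\to[1,2]$, problem \eqref{MP} has a solution. If such functions $\gamma_m$ converge uniformly to $\gamma$, then solutions for $\gamma_m$ from a fixed $X_0$ are tight in $C(\re_+,M_F)$, and every limit point solves \eqref{MP} for $\gamma$.
\end{lemma}

Indeed, all processes with a rate in $[1,2]$ have the same mean measure and uniformly bounded moments of the total mass. This gives tightness by Jakubowski's criterion and allows passage to the limit in \eqref{MP}. For existence, one applies this to processes whose rate is frozen on short time intervals.

\subsection{Proof of Theorems \ref{T-scalar} and \ref{T-sbm}}

\paragraph{Step 1. Construction of the Rate}
The function $\sqrt{V_j}$ is Lipschitz with constant $Cn_j^\ell$. In Case H we can take $\ell=(1-\delta)/(2\delta)$, by Assumption A. In Case B we can take $\ell=2$, because $|Y_k(\mu)-Y_k(\nu)|\le Ck\,d_V(\mu,\nu)$. The map $(y,z)\mapsto4\wedge\big(y^2/(z\vee\frac12)\big)$ is Lipschitz, so $\hat a_j$ also has Lipschitz constant $Cn_j^\ell$.

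In both cases the assumption on $\beta$ says that $\ell\beta<(1-\beta)/2$. Choose $\rho<1/2$ with $\ell\beta<\rho(1-\beta)$, and let $c_j$ and $T$ be as in Lemma \ref{L-read}. Put
\[
\phi_j(z)=c_j\wedge4\big(z-1-\tfrac14c_j\big)_+,\qquad
\mathbf a=1+\sup_{j\ge j_0}\phi_j\circ\hat a_j .
\]
Thus $\phi_j(z)=0$ for $z\le1+c_j/4$, and $\phi_j(z)=c_j$ for $z\ge1+c_j/2$. We have $1\le\mathbf a\le1+c_{j_0}$, and the $\beta$-H\"older seminorm of $\mathbf a$ is at most
\[
C\sup_{j\ge j_0}c_j^{1-\beta}n_j^{\ell\beta},
\]
which tends to zero as $j_0\to\infty$. For large $j_0$, the coefficients $\sigma=\sqrt{\mathbf a}$ and $\gamma=\mathbf a$ satisfy the bounds in the two theorems.

Put $\theta_j=\log(16/c_j)/(2\lambda_{n_j})$ and $t_j=\sum_{i\ge j}\theta_i$. Then $\int_{\theta_j}^\infty\varrho_j\le c_j/16$ and $t_j\to0$. We take $j_0$ so large that $t_{j_0}\le T$ and Lemma \ref{L-read} applies.

\paragraph{Step 2. Two Approximations}
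For $m\ge j_0$ define
\[
\mathbf a_m^-=1+\max_{j_0\le j\le m}\phi_j\circ\hat a_j,\qquad\mathbf a_m^+=\mathbf a_m^-\vee(1+c_{m+1}).
\]
These functions are Lipschitz, and both are within $c_{m+1}$ of $\mathbf a$. We consider solutions with these rates and work on the event \eqref{good}.

Let $X$ have rate $\mathbf a_m^-(X_t)$. Suppose that there is a first time $t\le T$ at which $\hat a_j(X_t)\ge1+c_j/4$ for some $j\in[j_0,m]$. The rate equals $1$ before $t$, so \eqref{good} gives $\hat a_j(X_t)\le1+c_j/16$. This is a contradiction. Hence the rate equals $1$ on $[0,T]$, and
\begin{equation}\label{low}
P\big(\hat a_{j_0}(X_T)\le1+c_{j_0}/16\big)\ge3/4 .
\end{equation}

Now let $X$ have rate $\mathbf a_m^+(X_t)$. We show by downward induction on $j$ that this rate is at least $1+c_j$ on $[t_j,T]$. For $j=m+1$ this holds by definition. Assume it for $j+1$, and let $t\in[t_j,T]$. The rate is at least $1+c_{j+1}$ on $[t-\theta_j,t]$, and $c_{j+1}\ge0.7c_j$. By \eqref{good},
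\[
\hat a_j(X_t)\ge(1+c_{j+1})\Big(1-\frac{c_j}{16}\Big)-\frac{c_j}{16}\ge1+\Big(0.7-\frac3{16}\Big)c_j\ge1+\frac{c_j}2 .
\]
So $\phi_j(\hat a_j(X_t))=c_j$, which completes the induction. In particular,
\begin{equation}\label{high}
P\big(\hat a_{j_0}(X_T)\ge1+c_{j_0}/2\big)\ge3/4 .
\end{equation}

\paragraph{Step 3. Passage to the Limit}
By Lemma \ref{L-tight} or Lemma \ref{L-tight2}, each of the two sequences has a limit point that is a solution with rate $\mathbf a$. The events in \eqref{low} and \eqref{high} are closed, so one limit satisfies \eqref{low} and the other satisfies \eqref{high}. The two events are disjoint, and therefore the two laws differ. \qed

\begin{remark}\rm
On the circle, $\sqrt{V_j}$ has Lipschitz constant $Cn_j^{1/2+r}$ in the Sobolev norm of $H^{-r}$, $r\ge0$. With $\ell=1/2+r$, the proof gives non-uniqueness for a coefficient that is $\beta$-H\"older in $H^{-r}$, for any $\beta<1/(2+2r)$. So some lower bound on the index is needed even when continuity is measured in a negative Sobolev norm.
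\end{remark}

\begin{thebibliography}{99}

\bibitem{ABBP} S.~R. Athreya, M.~T. Barlow, R.~F. Bass and E.~A. Perkins. Degenerate stochastic differential equations and super-Markov chains. {\em Probab. Theory Related Fields}, 123:484--520, 2002.

\bibitem{ABGP} S.~R. Athreya, R.~F. Bass, M.~Gordina and E.~A. Perkins. Infinite dimensional stochastic differential equations of Ornstein--Uhlenbeck type. {\em Stochastic Process. Appl.}, 116:381--406, 2006.

\bibitem{BP04} R.~F. Bass and E.~A. Perkins. Countable systems of degenerate stochastic differential equations with applications to super-Markov chains. {\em Electron. J. Probab.}, 9:634--673, 2004.

\bibitem{BP12} R.~F. Bass and E.~A. Perkins. On uniqueness in law for parabolic SPDEs and infinite-dimensional SDEs. {\em Electron. J. Probab.}, 17, no.~36, 2012.

\bibitem{Cam} S.~Campanato. Propriet\`a di h\"olderianit\`a di alcune classi di funzioni. {\em Ann. Scuola Norm. Sup. Pisa}, 17:175--188, 1963.

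\bibitem{DZ} G.~Da~Prato and J.~Zabczyk. {\em Stochastic Equations in Infinite Dimensions}. Second edition, Cambridge University Press, 2014.

\bibitem{DKS} A.~Dembo, A.~Kagan and L.~A. Shepp. Remarks on the maximum correlation coefficient. {\em Bernoulli}, 7:343--350, 2001.

\bibitem{GG} D.~Gatarek and B.~Goldys. On weak solutions of stochastic equations in Hilbert spaces. {\em Stochastics Stochastics Rep.}, 46:41--51, 1994.

\bibitem{Han1} Y.~Han. Exponential ergodicity of stochastic heat equations with H\"older coefficients. arXiv:2211.08242.

\bibitem{Han2} Y.~Han. Stochastic heat equation with nondegenerate H\"older diffusion coefficient: uniqueness below the three-fourth threshold. arXiv:2608.01279, 2026.

\bibitem{Han3} Y.~Han. Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime. arXiv:2611.07310, 2026.

\bibitem{HR} M.~Huebner and B.~L. Rozovskii. On asymptotic properties of maximum likelihood estimators for parabolic stochastic PDE's. {\em Probab. Theory Related Fields}, 103:143--163, 1995.

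\bibitem{Led} M.~Ledoux. {\em The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{LS} Li and Sun. Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion. arXiv:2612.17220, 2026.

\bibitem{LXY1} P.-S. Li, J.~Xiong and X.~Yang. Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient. arXiv:2611.26544, 2026.

\bibitem{LXY2} P.-S. Li, J.~Xiong and X.~Yang. Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise. arXiv:2612.06210, 2026.

\bibitem{MR} S.~M\'el\'eard and S.~Roelly. Interacting measure branching processes. Some bounds for the support. {\em Stochastics Stochastics Rep.}, 44:103--121, 1993.

\bibitem{MMP} C.~Mueller, L.~Mytnik and E.~Perkins. Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients. {\em Ann. Probab.}, 42:2032--2112, 2014.

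\bibitem{MN} L.~Mytnik and E.~Neuman. Pathwise uniqueness for the stochastic heat equation with H\"older continuous drift and noise coefficients. arXiv:1405.4630, 2014.

\bibitem{MP} L.~Mytnik and E.~Perkins. Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case. {\em Probab. Theory Related Fields}, 149:1--96, 2011.

\bibitem{Nad} N.~Nadirashvili. Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 24:537--549, 1997.

\bibitem{vN} J.~von Neumann. Probabilistic logics and the synthesis of reliable organisms from unreliable components. In {\em Automata Studies}, pages 43--98. Princeton University Press, 1956.

\bibitem{Per} E.~Perkins. Dawson--Watanabe superprocesses and measure-valued diffusions. In {\em Lecture Notes in Math.} 1781, pages 125--324. Springer, 2002.

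\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan. {\em Multidimensional Diffusion Processes}. Springer, 1979.

\bibitem{Zam} L.~Zambotti. An analytic approach to existence and uniqueness for martingale problems in infinite dimensions. {\em Probab. Theory Related Fields}, 118:147--168, 2000.

\end{thebibliography}
\end{document}
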